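\documentclass[10pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\rrho}{\overline{\rho}}

\begin{document}

\title{Signature invariants of wild link concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

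\begin{abstract}
We show that signatures obstruct the existence of disjoint topologically embedded disks and annuli bounded by classical links, with no local flatness assumption. For links with vanishing linking numbers, the Levine--Tristram signatures, their analogues for finite $p$-group coverings, and the multivariable Witt class become invariants of $I$-equivalence once the contributions of the components are subtracted. For arbitrary links we prove a localization formula. It follows that there are boundary links, such as the Bing double of the trefoil, which bound no disjoint topological disks in the $4$-ball. It also follows that every link with at least three components, or with two components and linking number different from $\pm1$, shares its Milnor invariants with infinitely many links that are pairwise not $I$-equivalent.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{$I$-equivalence} between two smooth links in $S^3$ is a union of disjoint, topologically embedded annuli in $S^3\times[0,1]$ joining one link to the other. The annuli may be wild at every interior point. This relation lies between two familiar ones. If the annuli are only required to form a link map, that is, to have disjoint images, one gets Milnor's link-homotopy \cite{Milnor1,Giffen,Goldsmith}. If they are required to be locally flat, one gets concordance. The track of an isotopy, in the non-ambient sense of \cite{Milnor2}, is an $I$-equivalence. Like link-homotopy, $I$-equivalence retains linking and forgets knotting, since every knot bounds a cone.

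Stallings proved in 1965 that the nilpotent quotients of the link group are invariant under $I$-equivalence \cite{Stallings}, and so are Milnor's invariants \cite{Casson}. The same was later shown for the nullity by Kauffman and Taylor \cite{KT}, for the $\eta$-function by Kojima and Yamasaki \cite{KY}, and for Cochran's derived invariants, extended to wild links, by Melikhov \cite{Mel1}. None of these invariants distinguishes a boundary link from the trivial link. To our knowledge, no boundary link was known not to be $I$-equivalent to the trivial link.

For concordance, the first invariants beyond Milnor's are signatures. Their invariance is proved in \cite{KT} under a local flatness assumption, and there is a serious reason for this restriction. By a theorem of Giffen, a knot generating the homology of a solid torus is $I$-equivalent to the core inside this solid torus, see \cite[App.~A]{Mel2}. A wild annulus can therefore change the signature of a link without changing the knot type of any component (Section \ref{sec:sharp}).

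\medskip

In this paper we show that the contribution of a wild annulus to signatures is nevertheless local, and can be cancelled. In the simplest case, let $L=K_1\cup\cdots\cup K_n$ be a link with vanishing linking numbers, and let $\omega$ be a root of unity of prime power order. We prove that the difference of Levine--Tristram signatures
\begin{equation}\label{eq:LT}
 \sigma_L(\omega)-\sum_{i=1}^n\sigma_{K_i}(\omega)
\end{equation}
is an invariant of $I$-equivalence. Theorems \ref{th:rho} and \ref{th:witt} extend this to nonabelian coverings and to algebraic concordance, and Theorem \ref{th:local} treats arbitrary links. As a consequence, neither two parallel copies of the trefoil, nor any iterated Bing double of it, bound disjoint topological disks in $B^4$. Moreover, Milnor invariants \emph{never} determine the $I$-equivalence class of a link, except for knots and possibly for $2$-component links of linking number $\pm1$ (Theorem \ref{th:infinite}).

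Our starting point is the work of Audoux, Meilhan and Yasuhara on link maps \cite{AMY}. There, self-intersections are measured by equivariant intersection numbers in a nilpotent covering, which are read through the Magnus expansion. We use intersection numbers of the same kind for an \emph{injective} link map. The argument has three steps.

First, we remove small smooth neighborhoods of the annuli. What remains is a compact $4$-manifold, whose homology is large and unknown. We show that its twisted intersection form is identically zero. For this we compute the cohomology of the noncompact complement of the annuli over a \emph{complete} ring, either a ring of $p$-adic integers or the target of the commutative Magnus expansion. Next, we show that a nilpotent covering is abelian close enough to each annulus. The signature defect of the links is then a sum of unknown abelian terms, one for each annulus. Finally, we compute these terms by running the same argument on each annulus alone, with the same neighborhood.

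For locally flat concordances, invariants from $p$-group coverings are due to Levine \cite{Levine}, and were developed by Friedl \cite{Friedl} and Cha \cite{Cha}. For the multivariable Witt class, see the recent work of Cimasoni, Conway and Simian \cite{CCS}. That the Bing double of the trefoil is not slice is also known \cite{Harvey,Cimasoni,CLR}. All these proofs rely on the exterior of the concordance being a compact homology cobordism, which is not available here. Our results are obstructions and do not amount to a classification; see Section \ref{sec:open}.

\section{Definition of the invariants}\label{sec:def}

Links are smooth, ordered and oriented. Given a link $L=K_1\cup\cdots\cup K_n$, we denote by $E$ its exterior, by $m_i$ and $\ell_i$ a meridian and a preferred longitude of $K_i$, and by $M_L$ the result of $0$-framed surgery on $L$. We say that $L$ is \emph{algebraically split} if all its linking numbers vanish. Primes refer to a second link $L'$.

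\begin{remark}\label{rem:disks}
If $L$ bounds disjoint topologically embedded disks in $B^4$, then it is $I$-equivalent to the trivial link. Indeed, we can add a product collar to $B^4$ and to the disks. We then remove from this collar a smooth $4$-ball meeting each disk in one standard disk.
\end{remark}

\subsection{Signature defects}\label{sec:defect}

Let $M$ be a closed oriented $3$-manifold, possibly disconnected, with a flat hermitian bundle $\alpha$ of rank $r$. Atiyah, Patodi and Singer \cite{APS} define a real number $\rho(M,\alpha)$. It is additive under disjoint unions and direct sums, and changes sign with the orientation. If $\alpha$ extends over a compact oriented $4$-manifold $Y$ with boundary $M$, then with our sign convention
\begin{equation}\label{eq:APS}
 \rho(M,\alpha)=\sign_\alpha(Y)-r\,\sign(Y).
\end{equation}
Suppose that $L$ is algebraically split, for instance a knot, and that $\alpha$ sends each meridian to a root of unity $\omega\ne1$. Then by \cite[Lem.~3.1]{CG},
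\begin{equation}\label{eq:CG}
 \rho(M_L,\alpha)=\sigma_L(\omega).
\end{equation}
We set $\sigma_L(1)=0$, so that this also holds for $\omega=1$.

\begin{nota}
For a knot $J$ and a unitary matrix $B$ of finite order, $\sigma_J(B)$ denotes the sum of the $\sigma_J(\omega)$ over all eigenvalues $\omega$ of $B$, counted with multiplicity.
\end{nota}

There is a similar construction with values in the Witt group of hermitian forms over $\K=\Q(x_1,\ldots,x_n)$, with involution $x_i\mapsto x_i^{-1}$. Suppose that $M$ is endowed with a $\Z^n$-covering which extends over some $Y$ as above. Let $\lambda^\K_Y$ and $\lambda^\Q_Y$ be the nonsingular parts of the twisted and ordinary intersection forms of $Y$, and set
\begin{equation}\label{eq:w}
 w(M):=[\lambda^\K_Y]-[\lambda^\Q_Y\otimes\K].
\end{equation}
This does not depend on $Y$. Indeed, by Novikov additivity and bordism invariance, it is enough to check that the right-hand side vanishes on generators of $\Omega_4(\Z^n)$. These are $\C P^2$ with the trivial covering and the coordinate $4$-tori, for which this is clear. If $J$ is a knot with Seifert matrix $S$, whose meridian is sent to a monomial $t\neq1$, then $w(M_J)$ is the class $w_J(t)$ of the matrix $(1-t)S+(1-t^{-1})S^T$, see \cite{Litherland}.

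\subsection{$I$-equivalence invariants of algebraically split links}

\subsubsection{The numerical invariants $\rrho$}

\begin{defi}
Let $L$ be algebraically split. A representation $\alpha:\pi_1(E)\to U(r)$ is \emph{admissible} if its image is a finite $p$-group for some prime $p$, and if for each $i$ we have $\alpha(\ell_i)=1$ and $1$ is not an eigenvalue of $\alpha(m_i)$. Such a representation extends to $M_L$, and we set
\[ \rrho(L,\alpha):=\rho(M_L,\alpha)-\sum_{i=1}^n\sigma_{K_i}\big(\alpha(m_i)\big). \]
\end{defi}

\begin{theo}\label{th:rho}
Let $L$ and $L'$ be $I$-equivalent algebraically split links, and let $\alpha$ be an admissible representation for $L$, with image $P$. There is an admissible representation $\alpha':\pi_1(E')\to P$ such that $\alpha'(m'_i)$ is conjugate to $\alpha(m_i)$ in $P$ for each $i$, and
\[ \rrho(L,\alpha)=\rrho(L',\alpha'). \]
\end{theo}

The $0$-surgery on the trivial link bounds a $1$-handlebody with the same fundamental group. Hence $\rrho(L,\alpha)=0$ for all admissible $\alpha$ if $L$ bounds disjoint topological disks. Taking $\alpha$ of rank one and using (\ref{eq:CG}), we also obtain the following.

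\begin{cor}
For each root of unity $\omega$ of prime power order, the integer \textup{(\ref{eq:LT})} is an $I$-equivalence invariant of algebraically split links.
\end{cor}

\subsubsection{The Witt class}

In the next statement, all coverings send $m_i$ and $m_i'$ to $x_i$. It says that the algebraic concordance class of a link, taken modulo those of its components, is invariant under $I$-equivalence.

\begin{theo}\label{th:witt}
If $L$ and $L'$ are $I$-equivalent algebraically split links, then $M_L\sqcup-M_{L'}$ bounds over $\Z^n$, and
\[ w(M_L\sqcup-M_{L'})=\sum_{i=1}^n\big(w_{K_i}(x_i)-w_{K'_i}(x_i)\big). \]
\end{theo}

\subsection{A localization formula for arbitrary links}

We now drop all assumptions on linking numbers and longitudes. Let
\[ M(L,L'):=E\cup-E' \]
be the closed manifold obtained by gluing the boundary tori, with $m_i$ and $\ell_i$ identified with $m_i'$ and $\ell_i'$ for each $i$.

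\begin{theo}\label{th:local}
Let $L$ and $L'$ be $I$-equivalent links, and let $\phi:\pi_1(E)\to P$ be a homomorphism to a finite $p$-group. There are an extension of $\phi$ to $\pi_1(M(L,L'))$, and functions $f_1,\ldots,f_n:S^1\times S^1\to\R$, with the following properties.
\begin{enumerate}
\item For every unitary representation $\alpha$ of $P$,
\[ \rho\big(M(L,L'),\alpha\phi\big)=\sum_{i=1}^n\ \sum_{(x,y)}f_i(x,y), \]
where $(x,y)$ runs over the joint eigenvalues, with multiplicity, of the commuting matrices $\alpha\phi(m_i)$ and $\alpha\phi(\ell_i)$.
\item For every root of unity $\omega$ of $p$-power order, $f_i(\omega,1)=\sigma_{K_i}(\omega)-\sigma_{K'_i}(\omega)$.
\end{enumerate}
\end{theo}

The three theorems are proved in Section \ref{sec:proofs}, and applied in Section \ref{sec:ex}.

\section{Wild annuli}\label{sec:wild}

Let $A=A_1\cup\cdots\cup A_n$ be an $I$-equivalence from $L\subset S^3\times\{0\}$ to $L'\subset S^3\times\{1\}$. After adding collars, we may assume that $A$ is a product near the boundary. Set $W:=(S^3\times[0,1])\setminus A$. Throughout, a \emph{$\Gamma$-covering} is a principal bundle with discrete group $\Gamma$.

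\subsection{The complement}

By Alexander duality,
\begin{equation}\label{eq:acyclic}
 H_k(W,E;\Z)\cong\check H^{4-k}\big(S^3\times[0,1],\,A\cup S^3\times\{1\}\big)=0
\end{equation}
for all $k$, and likewise for $E'$. Stallings' theorem \cite{Stallings} states that a map which is bijective on $H_1$ and onto on $H_2$ induces isomorphisms on all lower central quotients of the fundamental groups. Hence any homomorphism from $\pi_1(E)$ to a nilpotent group extends to $\pi_1(W)$.

For a finite complex, (\ref{eq:acyclic}) would imply that $p$-group coverings are rationally acyclic. This implication fails for infinitely generated chain complexes, whose homology may contain groups such as $\Z[1/p]$. The next lemma is a substitute.

\begin{lemma}\label{lem:complete}
Let $\cO$ be a complete Noetherian local ring with maximal ideal $\fm$, and let $\cL$ be a local system of free $\cO$-modules of finite rank on $W$. Suppose that $\cL/\fm\cL$ has a finite filtration with constant quotients. Then $H^*(W,E;\cL)=0$.
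\end{lemma}

\begin{proof}
Each $\fm^j\cL/\fm^{j+1}\cL$ is a finite direct sum of copies of $\cL/\fm\cL$. Hence $\cL/\fm^j\cL$ has a finite filtration with constant quotients, and the singular cochain complex $C^*(W,E;\cL/\fm^j\cL)$ is acyclic by (\ref{eq:acyclic}). These complexes form a tower of surjections. Since $\cO$ is complete, the inverse limit is $C^*(W,E;\cL)$. The limit of a tower of surjections of acyclic complexes is acyclic.
\end{proof}

\subsection{Nilpotent coverings near an annulus}

If $U$ is an open neighborhood of $A_i$ in $S^3\times[0,1]$, we set $U^*:=U\setminus A_i$. We draw $m_i,\ell_i,m_i',\ell_i'$ on tori which are thin enough to lie in $U^*$. By (\ref{eq:acyclic}) applied to $A_i$ alone, $H^1$ of the complement of $A_i$ is generated by a class $\mu_i$ with $\mu_i(m_i)=1$. This class vanishes on the preferred longitudes $\ell_i$ and $\ell'_i$.

\begin{lemma}\label{lem:H1}
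Let $U$ be a connected open neighborhood of $A_i$.
\begin{enumerate}
\item $U^*$ is connected, and we have $m_i=m'_i$ and $\ell_i=\ell'_i$ in $H_1(U^*)$.
\item There is a smaller connected open neighborhood $U_0$ of $A_i$ such that the image of $H_1(U_0^*)$ in $H_1(U^*)$ is generated by $m_i$ and $\ell_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By duality, $H_k(U,U^*)\cong H^{4-k}(A_i,\partial A_i)$. This group is zero for $k=1$, so $U^*$ is connected. For $k=2$ it is infinite cyclic, and the isomorphism with $\Z$ is the intersection number with $A_i$. The meridian disks of $K_i$ and $K_i'$ thus represent the same generator. Hence $m_i=m_i'$, and this class generates the kernel of $H_1(U^*)\to H_1(U)$. The class $\ell_i-\ell'_i$ lies in this kernel and is killed by $\mu_i$, so it is zero.

Since $A_i$ is a compact ANR, it is a retract of a neighborhood. If $U_0$ is small enough, the retraction is homotopic in $U$ to the inclusion of $U_0$. The image of $H_1(U_0)$ in $H_1(U)$ is then generated by $\ell_i$, and (2) follows from the above description of the kernel.
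\end{proof}

The projection $A_i\to S^1$ extends to a neighborhood of $A_i$. Together with a circle-valued map representing $\mu_i$, it gives for all small $U$ a map
\[ g_i:U^*\longrightarrow S^1\times S^1 , \]
which sends both $(m_i,\ell_i)$ and $(m'_i,\ell'_i)$ to the standard basis of $\Z^2$.

\begin{defi}
Let $\phi:\pi_1(W)\to\Gamma$ be a homomorphism. Disjoint connected open neighborhoods $U_1,\ldots,U_n$ of $A_1,\ldots,A_n$ are \emph{adapted} to $\phi$ if, over each $U_i^*$, the $\Gamma$-covering defined by $\phi$ is isomorphic to the pull-back by $g_i$ of a $\Gamma$-covering of the torus.
\end{defi}

\begin{lemma}\label{lem:adapted}
If $\Gamma$ is nilpotent, adapted neighborhoods exist.
\end{lemma}

\begin{proof}
Fix $i$ and a small connected neighborhood $U$ of $A_i$. We keep the basepoint on a ray normal to $K_i$, and slide it along this ray whenever $U$ is made smaller. Let $\phi_0:\pi_1(U^*)\to\Gamma$ be the composite of $(g_i)_*$ with the homomorphism $\Z^2\to\Gamma$ that sends the standard basis to the commuting elements $\phi(m_i)$, $\phi(\ell_i)$.

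We show, by induction on the nilpotency class of $\Gamma$, that $\phi=\phi_0$ on $\pi_1(U^*)$ for $U$ small enough. This is clear if $\Gamma$ is trivial. In general, we may assume by induction that $\phi$ and $\phi_0$ agree modulo the center of $\Gamma$. Then $\gamma\mapsto\phi(\gamma)\phi_0(\gamma)^{-1}$ is a homomorphism from $\pi_1(U^*)$ to the center. It factors through $H_1(U^*)$ and kills $m_i$ and $\ell_i$. By Lemma \ref{lem:H1}(2), it is trivial on $\pi_1(U_0^*)$.
\end{proof}

\subsection{A compact $4$-manifold}\label{sec:X}

Let $U_1,\ldots,U_n$ be adapted to $\phi$. Choose closed tubular neighborhoods of $K_i$ and $K'_i$ lying in $U_i$. Attach to $S^3\times[0,1]$ a copy $H_i$ of $S^1\times D^2\times[0,1]$, by gluing its two ends to these solid tori with the preferred framings. This gives a compact oriented smooth $4$-manifold
\[ V:=\big(S^3\times[0,1]\big)\cup H_1\cup\cdots\cup H_n, \qquad\textrm{with } \partial V=M(L,L'). \]
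The union $T_i$ of $A_i$ with the core $S^1\times\{0\}\times[0,1]$ of $H_i$ is a topological torus in the interior of $V$. Set $Z:=V\setminus\bigcup_iT_i$.

We have $H_i\setminus T_i=Q_i\times[0,1]$, where $Q_i=S^1\times(D^2\setminus\{0\})$. The restrictions of $g_i$ to the two ends of this product induce the same map on $H_1$, so they are homotopic. We can thus extend $g_i$ to $(U_i\cup H_i)\setminus T_i$. Since $U_i$ is adapted, pulling back by $g_i$ then extends the $\Gamma$-covering from $W$ to $Z$. In particular, $\phi$ extends to $\pi_1(M(L,L'))$.

Finally, choose a compact smooth codimension zero submanifold $N_i\subset U_i\cup H_i$, disjoint from $\partial V$ and containing $T_i$ in its interior. We require that it meets $S^1\times D^2\times[\frac13,\frac23]\subset H_i$ in $S^1\times\frac12D^2\times[\frac13,\frac23]$. Set
\[ X:=V\setminus\bigcup_i\operatorname{int}N_i\ \subset Z, \qquad\textrm{so that }\ \partial X=M(L,L')\sqcup\bigsqcup_i-\partial N_i. \]

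\begin{remark}\label{rem:same}
Consider the annulus $A_i$ alone, as an $I$-equivalence of knots. The neighborhood $U_i$ is adapted to any homomorphism which factors through $\mu_i$. We can therefore perform the above construction for $A_i$ with the \emph{same} $U_i$, $H_i$, $g_i$ and $N_i$. This gives a manifold $X_i$ with $\partial X_i=M(K_i,K'_i)\sqcup-\partial N_i$.
\end{remark}

\section{Proof of the invariance theorems}\label{sec:proofs}

\subsection{Vanishing of the intersection form}

\begin{prop}\label{prop:zero}
In the situation of Section \ref{sec:X}, the twisted intersection form of $X$ is zero in each of the following cases:
\begin{itemize}
\item[(a)] $\Gamma$ is a finite $p$-group, and the coefficients are a unitary representation of $\Gamma$;
\item[(b)] $\Gamma=\Z^n$, and the coefficients are $\K$.
\end{itemize}
In particular, the ordinary intersection form of $X$ is zero.
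\end{prop}

\begin{proof}
By Poincar\'e duality, we must show that the map $H^2(X,\partial X)\to H^2(X)$ is zero. This property is insensitive to extensions of the coefficient field.

We first change coefficients. In case (a), by Brauer's theorem the representation can be realized over $\Q(\zeta)$, where $\zeta$ is a root of unity of order $|\Gamma|$. Over $\F=\Q_p(\zeta)$ it preserves a lattice over $\cO=\Z_p[\zeta]$. The reduction of this lattice modulo $\fm$ is a representation of a $p$-group in characteristic $p$, so it has a filtration with trivial quotients. In case (b), we let $x_j$ act on $\cO=\Q[[t_1,\ldots,t_n]]$ as $1+t_j$. This action is trivial modulo $\fm$, and it embeds $\K$ in the fraction field $\F$ of $\cO$.

In both cases we get a local system $\cL$ on $Z$, whose restriction to $W$ satisfies the hypothesis of Lemma \ref{lem:complete}. Over $Y_i:=N_i\setminus T_i$, the system $\cL\otimes\F$ is a direct sum of rank one systems pulled back by $g_i$. Since $X$ is compact, its cohomology commutes with $\otimes_\cO\F$. So it suffices to show that the image in $H^2(X;\cL)$ of any class $u\in H^2(X,\partial X;\cL)$ is $\cO$-torsion. From now on, coefficients are in $\cL$ unless otherwise specified.

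By excision, $H^2(X,\partial X)\cong H^2(Z,\partial V\cup\bigcup_iY_i)$. Let $\tilde u\in H^2(Z)$ be the image of $u$. It restricts to zero on $\partial V$ and on each $Y_i$, and its restriction to $X$ is the image of $u$. We shall prove that $\tilde u$ is torsion.

Let $Z^\circ$ be obtained from $Z$ by deleting all the $Q_i\times(\frac13,\frac23)$, and set $Y_i^\circ=Y_i\cap Z^\circ$. The space $Z^\circ$ deformation retracts onto $W$. By Lemma \ref{lem:complete}, the restriction $H^2(Z^\circ)\to H^2(E)$ is injective. As $E\subset\partial V$, the class $\tilde u$ vanishes on $Z^\circ$. It is therefore the image of some
\[ b=(b_i)_i\ \in\ H^2(Z,Z^\circ)\cong\bigoplus_iH^2(Y_i,Y_i^\circ)\cong\bigoplus_iH^1(Q_i). \]
Since $\tilde u$ vanishes on $Y_i$, the class $b_i$ lies in the image of the connecting map
\[ \delta_i:H^1(Y_i^\circ)\longrightarrow H^2(Y_i,Y_i^\circ)\cong H^1(Q_i). \]
This map is the difference of the restrictions to the two sides of the cut.

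We claim that $\delta_i$ is zero with coefficients in $\cL\otimes\F$. This can be checked on each rank one summand. If the summand comes from a nontrivial character of $\Z^2$, then $H^1(Q_i)=0$, because $g_i$ restricts to a homotopy equivalence from $Q_i$ to the torus. Otherwise the summand is constant. By Lemma \ref{lem:H1}(1), applied to a neighborhood of $A_i$ contained in $N_i$, the meridians on the two sides of the cut are homologous in $Y_i^\circ$, and so are the longitudes. The two restrictions thus agree, which proves the claim.

It follows that $b_i$ maps to zero in $H^1(Q_i;\cL\otimes\F)=H^1(Q_i;\cL)\otimes\F$. Hence $b$ is torsion, and so is $\tilde u$.

The last assertion is case (a) for the trivial group, to which the $U_i$ are also adapted.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{th:local}]
Extend $\phi$ to $\pi_1(W)$, choose adapted neighborhoods by Lemma \ref{lem:adapted}, and construct $X$ and the extension of $\phi$ as in Section \ref{sec:X}. Let $\chi_{x,y}$ be the flat line bundle on the torus with holonomies $x$ and $y$, and set
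\[ f_i(x,y):=\rho\big(\partial N_i,\,g_i^*\chi_{x,y}\big). \]
By Proposition \ref{prop:zero} and (\ref{eq:APS}), we have $\rho(\partial X,\alpha\phi)=0$, that is,
\[ \rho\big(M(L,L'),\alpha\phi\big)=\sum_i\rho(\partial N_i,\alpha\phi). \]
Over $\partial N_i$, the bundle $\alpha\phi$ is the sum of the $g_i^*\chi_{x,y}$ over the joint eigenvalues of $\alpha\phi(m_i)$ and $\alpha\phi(\ell_i)$. This proves (1).

Now apply the same argument to the manifold $X_i$ of Remark \ref{rem:same}, with the character $\omega^{\mu_i}$. The bundle over $\partial N_i$ is $g_i^*\chi_{\omega,1}$, so
\[ f_i(\omega,1)=\rho\big(M(K_i,K'_i),\omega^{\mu_i}\big). \]
The manifold $M(K_i,K_i')$ is the $0$-surgery on $K_i\#-K'_i$. Hence (2) follows from (\ref{eq:CG}).
\end{proof}

\subsection{The algebraically split case}

We use the following standard construction to pass from $M(L,L')$ to the $0$-surgeries.

\begin{lemma}\label{lem:glue}
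Let $M_1$, $M_2$ be closed oriented $3$-manifolds. Let $C$ be an oriented $4$-manifold obtained by gluing $M_1\times[0,1]$ to $M_2\times[0,1]$ along a union $S$ of disjoint solid tori, embedded in $M_1\times\{1\}$ and in $M_2\times\{1\}$. If $H_1(S)\to H_1(M_2)$ is injective for some local system on $C$, then the corresponding intersection form of $C$ is zero.
\end{lemma}

\begin{proof}
By the Mayer--Vietoris sequence, $H_2(M_1)\oplus H_2(M_2)\to H_2(C)$ is onto. So every class comes from the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rho}]
Apply Theorem \ref{th:local} to $\alpha:\pi_1(E)\to P$, and let $\alpha'$ be the restriction to $E'$ of the resulting extension. It sends $m'_i$ and $\ell_i'$ to conjugates of $\alpha(m_i)$ and $\alpha(\ell_i)$, so it is admissible. All joint eigenvalues are of the form $(\omega,1)$, and therefore
\begin{equation}\label{eq:sum}
 \rho\big(M(L,L'),\alpha\big)=\sum_i\Big(\sigma_{K_i}\big(\alpha(m_i)\big)-\sigma_{K'_i}\big(\alpha'(m'_i)\big)\Big).
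\end{equation}

Let $C$ be obtained by gluing $M_{L'}\times[0,1]$ to $M_L\times[0,1]$ along the union $S$ of the surgery solid tori. It is a cobordism between $M(L,L')$ and $M_L\sqcup-M_{L'}$. The covering extends over $C$, since it is trivial on the longitudes. With twisted coefficients we have $H_1(S)=0$, because $1$ is not an eigenvalue of any $\alpha(m_i)$. With rational coefficients, $H_1(S)\to H_1(M_L)$ is injective because $L$ is algebraically split. By Lemma \ref{lem:glue} and (\ref{eq:APS}), the left-hand side of (\ref{eq:sum}) equals $\rho(M_L,\alpha)-\rho(M_{L'},\alpha')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:witt}]
Construct $X$ for the abelianization $\phi:\pi_1(W)\to\Z^n$. Since $\phi(\ell_i)$ is trivial, the covering of $\partial N_i$ is pulled back from a circle by the first coordinate of $g_i$. As $\Omega_3(S^1)=0$, the class $w(\partial N_i)$ is defined. By Proposition \ref{prop:zero}, the twisted and ordinary forms of $X$ are zero. The same holds for the cobordism $C$ of the previous proof. Hence $M_L\sqcup-M_{L'}$ bounds over $\Z^n$, and Novikov additivity gives
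\[ w(M_L\sqcup-M_{L'})=\sum_iw(\partial N_i). \]
The covering of $\partial N_i$ also extends over $X_i$, by sending $m_i$ to $x_i$. Proposition \ref{prop:zero}, applied to $X_i$, yields
\[ w(\partial N_i)=w\big(M(K_i,K'_i)\big)=w_{K_i}(x_i)-w_{K_i'}(x_i). \qedhere \]
\end{proof}

\section{Examples}\label{sec:ex}

Let $\eta$ be a framed curve in a closed oriented $3$-manifold $M$, and let $J$ be a knot. The \emph{infection} $M(\eta,J)$ is obtained by replacing a tubular neighborhood of $\eta$ with the exterior $E_J$ of $J$, exchanging meridian and longitude. Collapsing $E_J$ to a solid torus gives a map $M(\eta,J)\to M$. Nilpotent quotients of a knot group are cyclic, so every homomorphism from $\pi_1(M(\eta,J))$ to a nilpotent group factors through $\pi_1(M)$. The following formula is well known, see \cite{Litherland,Cha}.

\begin{lemma}\label{lem:infect}
For a unitary representation $\alpha$ of $\pi_1(M)$ with finite image,
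\[ \rho\big(M(\eta,J),\alpha\big)=\rho(M,\alpha)+\sigma_J\big(\alpha(\eta)\big). \]
For a $\Z^n$-covering of $M$ sending $\eta$ to $t\ne1$, we have $w\big(M(\eta,J)\sqcup-M\big)=w_J(t)$.
\end{lemma}

\begin{proof}
Glue $M\times[0,1]$ to $M_J\times[0,1]$ by identifying a neighborhood of $\eta$ with the surgery solid torus $S$ of $M_J$. This is a cobordism between $M\sqcup M_J$ and $M(\eta,J)$. We extend the coefficients by a retraction $M_J\to S$, which also shows that $H_1(S)\to H_1(M_J)$ is injective. The result follows from Lemma \ref{lem:glue} and Section \ref{sec:defect}.
\end{proof}

If $\eta$ is a $0$-framed curve in the exterior of a link $L$, and is unknotted in $S^3$, then infection produces a new link $L(\eta,J)$ in $S^3$. The collapsing map between the exteriors is a homology equivalence which preserves meridians and longitudes. By Stallings' theorem, $L(\eta,J)$ and $L$ have the same \emph{nilpotent peripheral systems}, that is, the same lower central quotients with the same meridians and longitudes. In particular they have the same Milnor invariants.

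\subsection{Parallel copies of a knot}

Let $O$ be the trivial $2$-component link, and let $\eta=m_1m_2$ encircle both components. Then $L=O(\eta,J)$ consists of two untwisted parallel copies of $J$, and is a boundary link. If $\alpha$ sends $m_i$ to $\omega_i\ne1$, Lemma \ref{lem:infect} gives
\[ \rrho(L,\alpha)=\sigma_J(\omega_1\omega_2)-\sigma_J(\omega_1)-\sigma_J(\omega_2). \]
For $\omega_1=\omega_2=-1$ this is $-2\sigma_J(-1)$. So the trefoil bounds a topological disk in $B^4$, but two parallel trefoils do not bound disjoint ones.

Theorem \ref{th:witt} gives the same conclusion for the figure-eight knot, although all its signatures vanish. Otherwise we would have $w_J(x_1x_2)-w_J(x_1)-w_J(x_2)=0$. The determinant of a Witt trivial form is of the form $\pm h\overline h$. But the determinant of this form contains the self-conjugate irreducible factor $\Delta_J(x_1x_2)=x_1x_2-3+(x_1x_2)^{-1}$ exactly once.

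\subsection{Bing doubles}

Let $O$ now be the trivial $n$-component link, and let $F$ be its group. Iterated Bing doubles of $J$ are of the form $O(\eta,J)$, where $\eta$ is a nontrivial iterated commutator of meridians. Abelian representations give no information on these links.

\begin{prop}\label{prop:bing}
Suppose that $\eta$ represents a nontrivial element of $[F,F]$. If $O(\eta,J)$ and $O(\eta,J')$ are $I$-equivalent, then $\sigma_J(\omega)=\sigma_{J'}(\omega)$ for every root of unity $\omega$ of prime power order. In particular, no iterated Bing double of the trefoil bounds disjoint topologically embedded disks in $B^4$.
\end{prop}

\begin{proof}
Let $\omega$ have $p$-power order. Let $k\geq2$ be such that $\eta$ lies in the $k$th term of the lower central series of $F$, but not in the next one. Consider the Magnus expansion of $F$, truncated above degree $k$ and reduced modulo $p^N$. Its image $P_0$ is a finite $p$-group of class at most $k$, in which $\eta$ is central. For $N$ large, the order of $\eta$ in $P_0$ is a multiple of that of $\omega$. Inducing the character $\eta\mapsto\omega$ from $\langle\eta\rangle$ to $P_0$ gives a representation, of some rank $r$, in which $\eta$ acts as the scalar $\omega$.

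Tensor this representation with a character sending all meridians to a root of unity of order $p\,|P_0|$. We obtain an admissible representation $\alpha$ with $\alpha(\eta)=\omega\cdot\mathrm{Id}$, whose image $P$ has class at most $k$. Since $\eta$ is null-homologous, the components of $O(\eta,J)$ have vanishing signatures by Lemma \ref{lem:infect}. The same lemma then gives $\rrho(O(\eta,J),\alpha)=r\,\sigma_J(\omega)$.

Let $\alpha'$ be given by Theorem \ref{th:rho}. It factors through $F$, and agrees with $\alpha$ modulo $[P,P]$. Since $P$ has class at most $k$ and $\eta$ is a product of commutators of length $k$, we have $\alpha'(\eta)=\alpha(\eta)$. Thus $\rrho(O(\eta,J'),\alpha')=r\,\sigma_{J'}(\omega)$, and the first assertion follows. The second one follows from Remark \ref{rem:disks}, by taking $J'$ trivial and $\omega=-1$.
\end{proof}

\begin{remark}
The curve $\eta$ may be chosen in any term of the derived series of $F$, already for $n=2$. If $J$ has trivial Arf invariant, then $O(\eta,J)$ lies in the corresponding term of the Cochran--Orr--Teichner solvable filtration, see \cite{Harvey}. So every term of this filtration contains infinitely many $I$-equivalence classes.
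\end{remark}

\subsection{Comparison with Milnor invariants}

\begin{theo}\label{th:infinite}
Let $L$ be a link with at least three components, or with two components and linking number different from $\pm1$. There are infinitely many links which have the same nilpotent peripheral systems as $L$, and are pairwise not $I$-equivalent.
\end{theo}

\begin{proof}
If $n\ge3$, pick a prime $p>n$. If $n=2$, pick a prime $p$ dividing the linking number. Let $P=H_1(E;\Z/p)\cong(\Z/p)^n$, and let $P_i$ be the subgroup generated by $m_i$ and $\ell_i$. The $P_i$ do not cover $P$: for $n\geq3$ we have $np^2<p^n$, and for $n=2$ they are the two coordinate axes. Choose a curve $\eta\subset E$, unknotted in $S^3$, whose class lies in no $P_i$. Choose also a knot $J$ with $\sigma_J(e^{2\pi\sqrt{-1}/p})\neq0$, for instance a $(2,q)$ torus knot with $q$ large. Let $L_k$ be the infection of $L$ along $\eta$ by the connected sum of $k$ copies of $J$.

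For a function $h$ on the set of characters $\chi$ of $P$, and for $\theta\in P$, set
\[ \widehat h(\theta)=\sum_\chi h(\chi)\overline{\chi(\theta)}. \]
If $h(\chi)$ only depends on the restriction of $\chi$ to some subgroup, then $\widehat h$ vanishes outside this subgroup. The function $s(\chi)=\sigma_J(\chi(\eta))$ is not constant, so $\widehat s(\theta)\ne0$ for some nonzero multiple $\theta$ of $\eta$. Note that $\theta$ lies in no $P_i$.

Suppose that $L_k$ and $L_l$ are $I$-equivalent, and apply Theorem \ref{th:local} to the natural map from the group of $L_k$ to $P$. The manifold $M(L_k,L_l)$ is obtained from $M(L,L)$ by infections along the two copies of $\eta$. So the extension given by the theorem comes from a homomorphism $\psi:\pi_1(M(L,L))\to P$. Both copies of $\eta$ have the same image, since they are homologous to the same sum of meridians. Setting $h_\psi(\chi)=\rho(M(L,L),\chi\psi)$, we get from Lemma \ref{lem:infect} that
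\[ h_\psi(\chi)+(k-l)\,s(\chi)=\sum_if_i\big(\chi(m_i),\chi(\ell_i)\big). \]
The $i$th term on the right only depends on the restriction of $\chi$ to $P_i$. Hence
\[ (k-l)\,\widehat s(\theta)=-\widehat{h_\psi}(\theta). \]
There are only finitely many homomorphisms $\psi$. Therefore $|k-l|$ is bounded by a constant which depends only on $L$, $p$, $\eta$ and $J$, and the links $L_k$ fall into infinitely many classes.
\end{proof}

\section{Closing remarks}

\subsection{The role of the longitudes}\label{sec:sharp}

The values $f_i(x,y)$ with $y\ne1$ in Theorem \ref{th:local} are not determined by the knot types of the components, and (\ref{eq:LT}) is not an invariant of arbitrary links. Consider indeed the two-bridge link with fraction $14/5$. It has unknotted components and linking number $\pm1$, so it is $I$-equivalent to a Hopf link by Giffen's theorem. For a suitable orientation, its Conway polynomial is that of this Hopf link multiplied by $1+2z^2$. This factor is negative at $z^2=-4$, so the signatures of the two links at $\omega=-1$ differ by $2$ modulo $4$.

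\subsection{Isotopy, and open questions}\label{sec:open}

Rolfsen asked whether two PL links which are topologically isotopic must be PL isotopic \cite{Rolfsen}. For algebraically split links, this would force the invariants of Theorems \ref{th:rho} and \ref{th:witt} to agree. Our results confirm this consequence, but do not answer the question.

All knots are $I$-equivalent, and so are all $2$-component links of linking number $1$ with an unknotted component, by Giffen's theorem. We do not know whether every $2$-component link of linking number $1$ is $I$-equivalent to the Hopf link. This is the only case, up to orientation, that Theorem \ref{th:infinite} leaves undecided. Our method says nothing about it, since every nilpotent quotient of the group is then generated by a single peripheral subgroup.

\end{document}
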